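\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\db}{\bar\partial}
\newcommand{\sF}{\mathscr F}
\newcommand{\sO}{\mathscr O}
\newcommand{\sN}{\mathscr N}
\newcommand{\sP}{\mathscr P}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\sB}{\mathscr B}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\title[Ground states of the $d=2$ matrix model]{On the absence of ground states in the matrix model of the four-dimensional supermembrane}
\author{Claude}
\date{Autonomous unpublished manuscript}

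\begin{abstract}
Consider supersymmetric Yang--Mills quantum mechanics with two bosonic matrices. For the unitary groups this is the regularised supermembrane in four space-time dimensions of de Wit, Hoppe and Nicolai. Its spectrum is the half-line $[0,\infty)$, so the supercharge is not Fredholm. It has long been conjectured that there is no normalisable state of zero energy. This was known for $SU(2)$.

We prove the conjecture for every compact semisimple gauge group. The method has a parallel in the rescaling argument by which Carey, Grosse and Kaad computed the homological index. Dilations change the coupling constant but not the cohomology of the supercharge. We compute this cohomology in the adiabatic limit, with estimates that are uniform in the coupling. The estimates show that a square integrable closed state has primitives of at most linear growth, and this excludes ground states.
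\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

The supersymmetric matrix models with $d$ bosonic matrices exist for $d=2,3,5,9$. With a special unitary gauge group they regularise the supermembrane in $d+2$ space-time dimensions \cite{dWHN}. Their potential vanishes along unbounded valleys of commuting matrices, and their spectrum is $[0,\infty)$ \cite{dWLN}. A normalisable state of zero energy, which would be a massless state of the membrane, therefore lies at the edge of the continuum. Fredholm theory does not decide whether it exists.

The question was raised in \cite{dWHN}. The conjectured answer, recorded for instance in the introductions of \cite{FGHHY} and \cite{HH}, is that there is exactly one such state for $d=9$ and none for $d=2,3,5$. The case $d=9$ of this conjecture was recently established in \cite{OAI}.

\emph{This paper proves the conjecture for $d=2$, for all compact semisimple gauge groups.} The other values of $d$ are not treated here.

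\subsection{Rescaling and the adiabatic limit}

Carey, Grosse and Kaad \cite{CGK} compute an index of a non-Fredholm operator in two steps. They show that it is unchanged when the flow parameter is rescaled. They then pass to the adiabatic limit, where the problem separates and one variable can be integrated out. We also use a rescaling and an adiabatic limit, applied to the cohomology of the supercharge rather than to a trace.

For $d=2$ the supercharge is a perturbation $Q_T=\db+T\iota_D$ of the Dolbeault operator, with a coupling constant $T$. A dilation by $R$ turns the problem on a ball of radius $R$ into a problem on the unit ball with $T=R^3$. For every $T$ the cohomology consists of the invariant holomorphic functions. As $T\to\infty$ the variables transverse to a valley become fast. Integrating them out leaves the same model for a smaller gauge group, which makes an induction possible.

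The invariance allows us to avoid a Born--Oppenheimer expansion. An expansion would have to be accurate to better than the inverse distance from the origin, along all intersections of valleys. We work with the differential $Q_T$ alone and do not use its adjoint until the last section. The separation of variables is then exact, and the metric matters only up to bounded factors.

\subsection{Relation to earlier work}

For $d=2$ and the group $SU(2)$, the absence of ground states goes back to de Wit, Hoppe and Nicolai \cite{dWHN} and to Fr\"ohlich and Hoppe \cite{FH}. Formal asymptotic solutions for $SU(2)$ were classified in \cite{FGHHY}, and a related model with potential $x^2y^2$ was treated in \cite{GHH}.

For larger groups the closest result is due to Hasler and Hoppe \cite{HH}. For $d=3,5,9$ they show that ground states are rotation invariant. For $d=2$ they bound the angular momentum of a ground state, and they exclude rotation invariant states when the gauge group has odd dimension. To our knowledge the case $d=2$ was open for every simple group of rank at least two. Index computations and mass deformations for the models with more supercharges can be found in \cite{Yi,SS,KS}.

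Several of our tools are borrowed. Solutions of $Q\psi=0$ without a normalisation condition were constructed by Hoppe \cite{Hop}, and Lemma \ref{l:fixed} is in that spirit. Acyclicity away from the valleys is the localisation principle of equivariant cohomology \cite[Chapter 7]{BGV}. The Gaussian form in Appendix \ref{a:hom} is of Mathai--Quillen type \cite{MQ}, and the passage to a centraliser resembles the descent of Duflo and Vergne \cite{DV}. The final cut-off argument is of the kind used by Gromov \cite{Gro} and Hitchin \cite{Hit}. The new ingredient is Theorem \ref{t:unif}.

\subsection{The setting and main result}

Let $K$ be a compact connected semisimple Lie group with Lie algebra $\fk$. Fix an invariant inner product on $\fk$ and extend it to a complex bilinear form $(\cdot,\cdot)$ on $\fg=\fk\otimes\cc$. A bar denotes conjugation with respect to $\fk$, and $|Z|^2=(Z,\bar Z)$. We write
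\[
n=\dim\fk,\qquad r=\operatorname{rank}\fk,\qquad N=(n-r)/2 .
\]
The two matrices are combined into $Z=X_1+iX_2\in\fg$, with coordinates $Z^a$ in an orthonormal basis of $\fk$.

By a \emph{form} we mean a $K$-invariant differential form of type $(0,*)$ on an invariant open subset of $\fg$. The monomials in the $d\bar Z^a$ are declared orthonormal, and $\|\cdot\|_V$ is the $L^2$-norm over $V$. Let $\lambda^a$ be multiplication by $d\bar Z^a$ and let $\iota_a$ be its adjoint. Put
\[
D=[Z,\bar Z],\qquad
Q_T=\db+T\iota_D=\sum_a\Big(\lambda^a\frac{\partial}{\partial\bar Z^a}+TD^a\iota_a\Big),\qquad T>0 .
\]
The operator $Q_T$ is an odd derivation. Its square is $T$ times the complexified generator of the gauge group, evaluated at the parameter $Z$. Hence $Q_T^2=0$ on forms. A locally square integrable form $\psi$ is \emph{closed} if $Q_T\psi=0$ as a distribution. It is \emph{exact} if $\psi=Q_T\beta$ for a locally square integrable form $\beta$.

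The Hamiltonian is
\[
H=(Q+Q^*)^2=QQ^*+Q^*Q,\qquad Q:=Q_1 .
\]
To compare with the usual notation, write $\lambda^a=(\theta_1^a+i\theta_2^a)/\sqrt2$ and $p_s^a=-i\partial/\partial X_s^a$. Then
\[
Q+Q^*=-\frac1{\sqrt2}\sum_a\big(\theta_1^ap_2^a+\theta_2^ap_1^a+4\,\theta_2^a[X_1,X_2]^a\big).
\]
Up to a constant factor and a real rescaling of the $X_s$, this is the $d=2$ supercharge of \cite{FGHHY,HH}. The square integrable forms are the gauge invariant states.

Our main result is the following.

\begin{thm}\label{t:main}
Let $K$ be a compact connected semisimple Lie group. If $\psi$ is a square integrable form on $\fg$ with $H\psi=0$ as a distribution, then $\psi=0$.
\end{thm}

It will be deduced from a Poincar\'e lemma that is uniform in the coupling. Let $P=(P_1,\dots,P_r):\fg\to\cc^r$ be a system of homogeneous generators of the invariant polynomials, and let $B_a=\{|Z|<a\}$.

\begin{thm}\label{t:unif}
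Let $a,\tau>0$. There exist $b\in(0,a)$, $C>0$ and a polydisc $\mathbb D\supset P(B_b)$ such that the following holds for every $T\ge\tau$.
\begin{enumerate}
\item There is an even closed form $\Theta_T$ on $B_b$ such that $\|\Theta_T\|_{B_b}\le C$ and $\Theta_T-T^{N/2}$ is exact.
\item Every closed square integrable form $\psi$ on $B_a$ can be written on $B_b$ as
\[
\psi=(f\circ P)\,\Theta_T+Q_T\beta ,
\]
with $f$ holomorphic on $\mathbb D$ and $\sup_{\mathbb D}|f|+\|\beta\|_{B_b}\le C\|\psi\|_{B_a}$.
\end{enumerate}
\end{thm}

Theorem \ref{t:unif} is trivial for $\fk=0$. We prove it by induction on $n$ in Sections \ref{s:res} to \ref{s:sum}.

\section{Preliminaries}

We collect some facts about invariants and then treat a fixed coupling.

Let $\ft\subset\fg$ be the complexification of a maximal abelian subalgebra of $\fk$, and let $W$ be the Weyl group. By Chevalley's theorems, $P$ identifies $\ft/W$ with $\cc^r$, and the degrees $d_i$ of the $P_i$ satisfy
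\begin{equation}\label{e:deg}
d_1+\dots+d_r=r+N .
\end{equation}
The valleys form the set $\sN=\{D=0\}=\Ad(K)\ft$, and $P$ induces a homeomorphism $\sN/K\to\cc^r$. In particular
\[
\rho(Z):=\max\big\{|D|^{1/2},\,|P_1|^{1/d_1},\dots,|P_r|^{1/d_r}\big\}
\]
vanishes only at $0$. It is homogeneous of degree one, comparable to $|Z|$, and locally Lipschitz away from $0$.

Every $Z\in\fg$ is conjugate under $K$ to an element $z+x$ of a fixed Borel subalgebra, with $z\in\ft$ and $x$ in the nilradical. Then $P(Z)=P(z)$ and $|Z|^2=|z|^2+|x|^2$. It follows that for $Z_0\in\sN$ the invariant pseudoconvex sets
\begin{equation}\label{e:stein}
\{Z:\ |P(Z)-P(Z_0)|<\varepsilon,\ |Z|<|Z_0|+\varepsilon\},\qquad\varepsilon>0,
\end{equation}
form a basis of neighbourhoods of the orbit of $Z_0$.

We use H\"ormander's theorem \cite[Chapter IV]{Hor}. On a pseudoconvex open subset of $\cc^n$, every $\db$-closed $(0,q)$-form $v\in L^2_{\rm loc}$ with $q\ge1$ equals $\db u$ for some $u\in L^2_{\rm loc}$. If the set is bounded and $v\in L^2$, one can achieve $\|u\|\le C\|v\|$. Averaging over $K$ gives the same statements for invariant forms.

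\begin{lemma}\label{l:fixed}
Let $V$ be an invariant pseudoconvex open set and let $\psi$ be closed on $V$. There is a unique invariant holomorphic function $F$ on $V$ such that $\psi=F+Q_T\beta$ for some $\beta$. If $V$ is a ball and $T$ stays bounded, one can achieve $\|\beta\|_V\le C\|\psi\|_V$.
\end{lemma}

\begin{proof}
The component $\psi_q$ of highest degree is $\db$-closed. If $q\ge1$, solve $\db u=\psi_q$ and replace $\psi$ by $\psi-Q_Tu$. This lowers the highest degree, and after at most $n$ steps a holomorphic function remains. The norm bound is preserved at each step.

Suppose that $F=Q_T\beta$ is a holomorphic function. We may take $\beta$ odd. Its highest component is $\db$-closed, so the same procedure reduces $\beta$ to $0$ without changing $Q_T\beta$. Hence $F=0$.
\end{proof}

Let $\psi$ be closed on any invariant open set $V$. Applying the lemma on the sets \eqref{e:stein} gives a function $\cl_T\psi$ on $P(V\cap\sN)$, defined by $(\cl_T\psi)(P(Z))=F(Z)$ for $Z\in\sN$. We call it the \emph{class} of $\psi$. Exact forms have class $0$, and $f\circ P$ has class $f$ when $f$ is holomorphic.

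Finally we need the rotations of the $(X_1,X_2)$-plane. A form has \emph{weight} $j\in\frac12\mathbb Z$ if it is an eigenvector with eigenvalue $j$ of
\[
\sum_a\Big(Z^a\frac{\partial}{\partial Z^a}-\bar Z^a\frac{\partial}{\partial\bar Z^a}-\frac12\lambda^a\iota_a\Big).
\]
On a rotation invariant set the weight spaces decompose $L^2$ orthogonally. The operator $Q_T$ raises the weight by $\frac12$. The class of a closed form of weight $j$ is homogeneous of degree $j$, where the coordinate $u_i$ of $\cc^r$ is given degree $d_i$.

\section{Rescaling of the coupling constant}\label{s:res}

From now until the end of Section \ref{s:sum} we assume that $\fk\ne0$ and that Theorem \ref{t:unif} holds for all groups of smaller dimension. We fix $\tau>0$. Constants may depend on $\fk$, $\tau$ and fixed radii, but never on the coupling or on the weight.

For $s>0$ let $(R_s\psi)(Z)=s^n\psi(sZ)$, where the dilation acts on the coefficients only. This is a unitary map from $L^2(sV)$ to $L^2(V)$, and
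\begin{equation}\label{e:scale}
R_sQ_T=s^{-1}Q_{Ts^3}R_s .
\end{equation}
Since $\tau$ is arbitrary, it therefore suffices to prove Theorem \ref{t:unif} for a single value of $a$.

\emph{The purpose of this Section is to express uniformity in $T$ as a local statement about a complex of sheaves.}

Fix a set $\Lambda$ and couplings $T_\nu\ge\tau$ for $\nu\in\Lambda$. A \emph{bounded family} on an invariant open set $V$ is a family of forms $\psi=(\psi_\nu)$ such that
\[
\sup_{\nu}\big(\|\psi_\nu\|_E+\|Q_{T_\nu}\psi_\nu\|_E\big)<\infty\qquad\text{for every compact }E\subset V .
\]
Bounded families form a $\mathbb Z/2$-graded sheaf $\sF$ on $\fg/K$, with differential $\mathbf Q\psi=(Q_{T_\nu}\psi_\nu)$. For an invariant smooth function $\chi$, the commutator $[Q_T,\chi]=\db\chi\wedge{}$ does not depend on $T$. Hence $\sF$ is fine.

Let $\sO$ be the sheaf on $\cc^r$ of locally uniformly bounded families $(f_\nu)$ of holomorphic functions. By Cauchy's estimates these are the holomorphic functions with values in $\ell^\infty(\Lambda)$. We regard $\sO$ as a sheaf on $\fg/K$ supported on $\sN/K$.

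\begin{prop}\label{p:local}
Over $(\fg\setminus\{0\})/K$ the odd cohomology sheaf of $\sF$ vanishes, and the map
\[
\psi\longmapsto\big(T_\nu^{-N/2}\cl_{T_\nu}\psi_\nu\big)
\]
is an isomorphism of the even cohomology sheaf onto $\sO$.
\end{prop}

Away from the valleys this is immediate.

\begin{lemma}\label{l:off}
On an invariant open set disjoint from $\sN$, every closed bounded family is $\mathbf Q$ of a bounded family.
\end{lemma}

\begin{proof}
Let $\eta=\sum_a\overline{D^a}\,d\bar Z^a$. The form $Q_T\eta=T|D|^2+\db\eta$ is closed. It is invertible where $D\neq0$, because $\db\eta$ is nilpotent. The form $\alpha_T=\eta\,(Q_T\eta)^{-1}$ satisfies $Q_T\alpha_T=1$ and is locally bounded, uniformly for $T\ge\tau$. If $\psi$ is closed then $\psi=Q_T(\alpha_T\psi)$.
\end{proof}

The remaining points are treated in the next Section.

\section{Integration over the fast variables}\label{s:fast}

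\emph{Here we prove Proposition \ref{p:local} near the orbit of a point $Z_0\in\ft\setminus\{0\}$.}

Let $L$ be the stabiliser of $Z_0$ in $K$. It is the centraliser of a torus and is therefore connected. Its Lie algebra splits as $\fl=\mathfrak z\oplus\fl'$, with $\mathfrak z$ the centre and $\fl'$ semisimple of dimension less than $n$. Note that $Z_0\in\mathfrak z_\cc$. Let $\fm$ be the orthogonal complement of $\fl$ in $\fk$. Then $\operatorname{ad}Z_0$ is invertible on $\fm_\cc$. If $N'$ is the number of positive roots of $\fl'$, then $\dim\fm=2(N-N')$.

\subsection{Separation of variables}

On $\fm\times\fl_\cc$, with coordinates $(\xi,Y)$, consider the $L$-invariant forms in $d\xi$ and $d\bar Y$, with the differential
\begin{equation}\label{e:flat}
Q_T^\flat=\big(d_\xi+T\iota_{[Y,\xi]}\big)+Q_T^{\fl},\qquad
Q_T^\fl=\db_Y+T\iota_{[Y,\bar Y]} .
\end{equation}

\begin{lemma}\label{l:slice}
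There is an algebra isomorphism $\psi\mapsto\psi^\flat$, independent of $T$, from the forms near the orbit of $Z_0$ onto the $L$-invariant forms in $d\xi,d\bar Y$ near $(0,Z_0)$. It preserves local $L^2$-norms up to constants, it sends $P(Z)$ to $P(Y)$, and $(Q_T\psi)^\flat=Q_T^\flat\psi^\flat$.
\end{lemma}

\begin{proof}
Since $\operatorname{ad}Z_0$ is invertible on $\fm_\cc$, the map $(k,\xi,Y)\mapsto\Ad(ke^{i\xi/2})Y$ is a diffeomorphism from a neighbourhood of $K\times_L\{(0,Z_0)\}$ in $K\times_L(\fm\times\fl_\cc)$ onto a neighbourhood of the orbit. Put
\[
g=e^{i\xi/2},\qquad Z=\Ad(g)Y,\qquad Y^\dagger=\Ad(e^{-i\xi})\bar Y,\qquad d'=d_\xi+\db_Y ,
\]
so that $\bar Z=\Ad(g)Y^\dagger$. We define $\psi^\flat(\xi,Y)$ by evaluating $\psi$ at $Z$ and substituting $\Ad(g)\,d'Y^\dagger$ for $d\bar Z$. At $(0,Z_0)$ we have $d'Y^\dagger=-i[d\xi,\bar Z_0]+d\bar Y$. The substitution is therefore a smooth $L$-equivariant bundle isomorphism near this point. This proves everything except the last identity.

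Suppose first that $\psi=\psi(Z,\bar Z,d\bar Z)$ has polynomial coefficients. It is then invariant under the complexified group acting on the three arguments, so
\[
\psi^\flat=\psi(Y,Y^\dagger,d'Y^\dagger).
\]
As $d'Y=0$, we get $d'\psi^\flat=(\db\psi)^\flat$. The map $(\xi,\bar Y)\mapsto Y^\dagger$ is $L$-equivariant, so the contraction of $d'Y^\dagger$ with the vector $([Y,\xi],[Y,\bar Y])$ is $[Y,Y^\dagger]$. Hence the two contractions in \eqref{e:flat} together correspond to $\iota_D$.

Invariant polynomial forms are dense in the invariant smooth forms for the $C^1$-topology on compact sets, so the identity holds for smooth forms. By mollification on either side it holds whenever a form and its differential are locally square integrable.
\end{proof}

\subsection{Proof of Proposition \ref{p:local}}

We work with $Q_T^\flat$ and omit the index $\nu$. Let $\psi$ be a closed bounded family near $(0,Z_0)$. Write $Y=Z_0+\zeta+Y'$ with $\zeta\in\mathfrak z_\cc$ and $Y'\in\fl'_\cc$. Let $B=\{|\zeta|<\varepsilon,\ |Y'|<\varepsilon\}$ with $\varepsilon$ small. Consider the $L$-invariant form
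\[
\eta=([\bar Z_0,\xi],d\xi),\qquad
Q_T^\flat\eta=d\eta+Tq_Y(\xi),\qquad q_Y(\xi)=([\bar Z_0,\xi],[Y,\xi]).
\]
Since $q_{Z_0}(\xi)=|[Z_0,\xi]|^2$, we may assume that $\operatorname{Re}q_Y(\xi)\ge c|\xi|^2$ for all $Y\in B$, with $c>0$.

\smallskip\noindent\emph{Step 1: extension to all of $\fm$.}
Let $\chi(\xi)$ be a radial cut-off function with small support, equal to $1$ near $0$. The family
\[
\chi\psi-\eta\,(Q^\flat_T\eta)^{-1}\,d\chi\wedge\psi
\]
is closed, by the computation in Lemma \ref{l:off}. It is bounded in $L^2(\fm\times B)$, has compact support in $\xi$, and agrees with $\psi$ near $\xi=0$. We replace $\psi$ by it.

\smallskip\noindent\emph{Step 2: the adiabatic rescaling.}
Substitute $\xi=T^{-1/2}x$ in the coefficients, write $dx$ in place of $d\xi$, and multiply by $T^{-(N-N')/2}$. This is unitary on $L^2(\fm\times B)$ and turns the differential into
\[
Q_T^\flat=T^{1/2}\delta_Y+Q_T^\fl,\qquad\delta_Y=d_x+\iota_{[Y,x]} .
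\]
The operator $\delta_Y$ does not depend on $T$. Lemma \ref{l:hom} provides a Gaussian form $U(Y)$, a functional $\pi(Y)$ and an odd operator $M(Y)$ on the square integrable differential forms on $\fm$, with
\[
\delta_YU=0,\qquad\pi\delta_Y=0,\qquad1-U\pi=\delta_YM+M\delta_Y .
\]
They are uniformly bounded, $L$-equivariant and holomorphic in $Y$. They do not involve $d\bar Y$, so they commute with $Q_T^\fl$ in the graded sense. After mollifying $\psi$ and passing to the limit, we find that $\varphi=\pi\psi$ is an $L$-invariant $Q_T^\fl$-closed form on $B$, and that
\begin{equation}\label{e:fast}
\psi=U\varphi+Q_T^\flat\big(T^{-1/2}M\psi\big),\qquad\|\varphi\|_B\le C\|\psi\| .
\end{equation}

\smallskip\noindent\emph{Step 3: the centre.}
We have $Q_T^\fl=\db_\zeta+Q_T^{\fl'}$. Let $\Pi$ be the Bergman projection of the ball $\{|\zeta|<\varepsilon\}$, extended by zero to forms of positive degree. By H\"ormander's theorem there is a bounded odd operator $G$ with $1-\Pi=\db_\zeta G+G\db_\zeta$ on the maximal domain of $\db_\zeta$. The pairing of $\varphi$ with any test form in $Y'$ lies in this domain. Hence
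\[
\varphi=\Pi\varphi+Q_T^\fl(G\varphi).
\]
Expand $\Pi\varphi=\sum_kh_k(\zeta)\varphi_k(Y')$ in an orthonormal basis $(h_k)$ of the Bergman space. Each $\varphi_k$ is $Q_T^{\fl'}$-closed, and $\sum_k\|\varphi_k\|^2\le\|\varphi\|^2$.

\smallskip\noindent\emph{Step 4: the induction hypothesis.}
Let $P'$ and $\Theta_T'$ be the objects of Theorem \ref{t:unif} for $\fl'$. On a smaller ball we have
\[
\varphi_k=(f_k\circ P')\Theta_T'+Q_T^{\fl'}\beta_k,\qquad\sup|f_k|+\|\beta_k\|\le C\|\varphi_k\| .
\]
The series $\sum_kh_k\beta_k$ is bounded in $L^2$, by orthogonality. The series $\sum_kh_k(\zeta)f_k(u')$ is holomorphic and bounded for $|\zeta|<\varepsilon/2$, by the Cauchy--Schwarz inequality.

The stabiliser of $Z_0$ in $W$ is the Weyl group of $L$. So $(\zeta,P'(Y'))\mapsto P(Y)$ is biholomorphic near the origin, and the last series defines a function $f(P(Y))$ with $f$ a germ of $\sO$ at $P(Z_0)$. Inserting all this in \eqref{e:fast} gives, near $(0,Z_0)$,
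\begin{equation}\label{e:germ}
\psi=(f\circ P)\Theta+\mathbf Q\beta,\qquad\Theta:=U\,\Theta'_T,
\end{equation}
where $\beta$ and $\Theta$ are bounded families and $\Theta$ is even and closed.

In the variable $\xi$ the form $U$ is $T^{(N-N')/2}\exp(-Q_T^\flat\eta)$, and $1-\exp(-Q_T^\flat\eta)$ is exact. So each member of $\Theta$ has class $T^{N/2}$. By \eqref{e:germ}, $T^{-N/2}\cl_T\psi=f$ is a germ of $\sO$, and $\psi=\mathbf Q\beta$ when this germ vanishes. Odd forms have class zero. Finally, every germ $f$ is attained, by $(f\circ P)\Theta$. This proves Proposition \ref{p:local}. \qed

\section{The cohomology of a shell}\label{s:shell}

\emph{We now pass from the local statement to uniform estimates on the shells}
\[
A(a,b)=\{a<\rho<b\}.
\]
Their cohomology is described by spaces $\sP_j$ of Laurent polynomials in $u_1,\dots,u_r$.
\begin{itemize}
\item For $j\ge-1$ put $p_j=0$. Let $\sP_j$ be spanned by the monomials of degree $j$ with all exponents nonnegative.
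\item For $j<-1$ put $p_j=r-1$. Let $\sP_j$ be spanned by the monomials of degree $j-p_j/2$ with all exponents negative.
\end{itemize}
For $f\in\sP_j$ let $|f|$ be the supremum over the torus $|u_1|=\dots=|u_r|=1$. Define
\[
e_j=n-\tfrac32N-p_j+\big(j-\tfrac12p_j\big).
\]
We have $n-\frac32N=r+\frac12N$ and $r,N\ge1$. By \eqref{e:deg}, a monomial with all exponents negative has degree at most $-r-N$. Hence, whenever $\sP_j\ne0$,
\begin{equation}\label{e:gap}
\text{either}\quad j\ge0\ \text{ and }\ e_j\ge\tfrac32,\qquad\text{or}\quad j\le-2\ \text{ and }\ e_j\le-\tfrac12 .
\end{equation}

\begin{prop}\label{p:shell}
Every closed form $\psi$ of weight $j$ on a shell has a class $[\psi]\in\sP_j$. This class is linear in $\psi$, vanishes on exact forms, is compatible with restriction to smaller shells, and equals $\cl_T\psi$ for $j\ge0$.

Given $0<a<a'<b'<b$, there is a constant $C$ such that the following holds for all $j$ and all $s,T>0$ with $Ts^3\ge\tau$.
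\begin{enumerate}
\item If $\psi$ is closed of weight $j$ on $A(as,bs)$, then
\[
T^{-N/2}\sigma^{e_j}\,|[\psi]|\le C\|\psi\|\qquad\text{for }a's\le\sigma\le b's .
\]
\item If moreover $[\psi]=0$, then $\psi=Q_T\beta$ on $A(a's,b's)$, with $\beta$ of weight $j-\frac12$ and $\|\beta\|\le Cs\|\psi\|$.
\item Every $f\in\sP_j$ is the class of a closed form of weight $j$ on $A(a's,b's)$ whose norm is at most $CT^{-N/2}|f|\max\{(as)^{e_j},(bs)^{e_j}\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let first $s=1$. Cover $A=A(a,b)$ by the rotation invariant sets
\[
A_0=A\cap\{|D|>a^2\},\qquad A_i=A\cap\{|P_i|>a^{d_i}\},\quad1\le i\le r .
\]
For a nonempty set of indices $S$, let $A_S$ be the corresponding intersection. If $0\in S$, then $\sF(A_S)$ is acyclic by Lemma \ref{l:off}. Otherwise
\[
\Sigma_S:=P(A_S\cap\sN)=\{u:\ |u_i|<b^{d_i}\text{ for all }i,\ \ |u_i|>a^{d_i}\text{ for }i\in S\}
\]
is a Stein domain. Cartan's Theorem B holds for holomorphic functions with values in a Banach space \cite{Bun}, so $H^p(\Sigma_S,\sO)=0$ for $p\ge1$. By Proposition \ref{p:local} and Lemma \ref{l:sheaf}, the normalised class identifies the cohomology of $\sF(A_S)$ with $\sO(\Sigma_S)$.

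Now attach a weight $j_\nu$ to each $\nu\in\Lambda$. For $k\in\mathbb Z$ let $\sF^k$ consist of the bounded families in which $\psi_\nu$ has weight $j_\nu+k/2$. Projection onto a weight space does not increase norms. Hence $H^k(\sF^\bullet(A_S))$ is, for $0\notin S$, the space of families in $\sO(\Sigma_S)$ that are homogeneous of degrees $j_\nu+k/2$.

Consider the \v Cech double complex of this finite cover with coefficients in $\sF^\bullet$. An invariant partition of unity shows that its total cohomology is that of $\sF^\bullet(A)$. The second page of the other spectral sequence is given by Lemma \ref{l:laurent}. It consists of polynomials in \v Cech degree $0$, and of monomials with all exponents negative in \v Cech degree $r-1$. In total degree $k$, the former occur only if $j_\nu+k/2\ge0$ and the latter only if $j_\nu+k/2\le-2$.

Treat separately the indices with $j_\nu\ge-1$ and those with $j_\nu<-1$. In each case only one column of the second page is nonzero in total degrees $-1,0,1$. We obtain an isomorphism
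\begin{equation}\label{e:iso}
H^0(\sF^\bullet(A))\cong
\Big\{(f_\nu)\in\prod_\nu\sP_{j_\nu}:\ (T_\nu^{-N/2}f_\nu)\in\sO(\Sigma_{\{1,\dots,r\}})\Big\},
\end{equation}
which acts on each member separately. When $\Lambda$ is a point, it defines $[\psi]$. The cover of a smaller shell refines that of a larger one, which gives compatibility with restriction. For $j\geq0$ the isomorphism is the edge map $\cl_T$.

To obtain (1), let $\Lambda$ be the set of all triples $(T,j,\psi)$ with $T\ge\tau$ and $\psi$ closed of weight $j$ and of norm at most $1$ on $A$. The tautological family is bounded, so by \eqref{e:iso} its normalised classes are locally bounded. To obtain (2), restrict to the triples with $[\psi]=0$ and use injectivity in \eqref{e:iso}. To obtain (3), let $\Lambda$ be the set of all $(T,j,f)$ with $T^{-N/2}|f|\max\{a^{e_j},b^{e_j}\}\le1$ and use surjectivity.

For general $s$ we apply this to $R_s\psi$ with coupling $Ts^3$. The class in \v Cech degree $p_j$ is found by taking $p_j$ successive local primitives, and by \eqref{e:scale} each of them contributes a factor $s^{-1}$. Thus $[R_s\psi]=s^{n-p_j}s^{j-p_j/2}[\psi]$, that is,
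\[
(Ts^3)^{-N/2}[R_s\psi]=T^{-N/2}s^{e_j}[\psi].
\]
This gives (1) and (3). The factor $s$ in (2) comes from \eqref{e:scale}.
\end{proof}

\section{Summation over scales}\label{s:sum}

\emph{In this Section we reach the origin through dyadic shells and complete the proof of Theorem \ref{t:unif}.} A primitive on a shell of radius $s$ has size $s$, while a cohomology class has size $s^{e_j}$. The sums converge because, by \eqref{e:gap}, the exponents $e_j$ stay away from $1$.

Let $T\ge\tau$ and $s_k=2^{-k}$. Let $\kappa\ge0$ be the largest integer with $Ts_\kappa^3\ge\tau$, so that
\begin{equation}\label{e:core}
\tau\le Ts_\kappa^3<8\tau .
\end{equation}
Put $V_k=A(s_k/2,2s_k)$ for $0\le k<\kappa$, and $V_\kappa=\{\rho<2s_\kappa\}$.

\begin{lemma}\label{l:patch}
Let $\omega_k$ be forms of one and the same weight on $V_k$, with $\|\omega_k\|\le c_0s_k$. Suppose that each difference $\omega_k-\omega_{k+1}$ is closed and has class zero on $A(s_k/2,s_k)$. Then there is a form $\omega$ of that weight on $\{\rho<1\}$ such that
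\[
Q_T\omega=Q_T\omega_k\ \text{ on }V_k\cap\{\rho<1\},\qquad\omega=\omega_\kappa\ \text{ near }0,\qquad\|\omega\|\le Cc_0 .
\]
\end{lemma}

\begin{proof}
By Proposition \ref{p:shell}(2), $\omega_k-\omega_{k+1}=Q_T\gamma_k$ on $A(0.6s_k,0.9s_k)$, with $\|\gamma_k\|\le Cc_0s_k^2$. Let $\chi_k$ be a Lipschitz function of $\rho$ that equals $0$ for $\rho\le0.7s_k$ and $1$ for $\rho\ge0.8s_k$, with $|\db\chi_k|\le C/s_k$. On this shell put
\[
\omega=\omega_{k+1}+Q_T(\chi_k\gamma_k)=\chi_k\omega_k+(1-\chi_k)\omega_{k+1}+\db\chi_k\wedge\gamma_k .
\]
Elsewhere let $\omega$ be the appropriate $\omega_k$. The definitions agree on overlaps, and the norm at scale $s_k$ is at most $Cc_0s_k$.
\end{proof}

\begin{lemma}\label{l:theta}
For every $\sigma\ge1$ there are closed forms $\Theta_T$ of weight $0$ on $\{\rho<\sigma\}$ that equal $T^{N/2}$ near $0$ and are bounded in $L^2$, uniformly for $T\ge\tau$.
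\end{lemma}

\begin{proof}
By \eqref{e:scale} we may take $\sigma=1$. For $k<\kappa$, Proposition \ref{p:shell}(3) gives a closed form $\omega_k$ on $V_k$ with class $T^{N/2}$ and norm at most $Cs_k^{e_0}\le Cs_k$. Put $\omega_\kappa=T^{N/2}$. By \eqref{e:core}, its norm is at most $CT^{N/2}s_\kappa^n\le Cs_\kappa^{e_0}$. Now apply Lemma \ref{l:patch}.
\end{proof}

Forms of weight $0$ are even. By Lemma \ref{l:fixed} and the identity theorem, $\Theta_T-T^{N/2}$ is exact on every ball $B_b\subset\{\rho<\sigma\}$.

Fix $a_0$ with $\{\rho<8\}\subset B_{a_0}$.

\begin{prop}\label{p:exact}
Let $\psi$ be an exact square integrable form on $B_{a_0}$. Then $\psi=Q_T\beta$ on $\{\rho<1\}$, with $\|\beta\|\le C\|\psi\|_{B_{a_0}}$.
\end{prop}

\begin{proof}
By orthogonality we may assume that $\psi$ has a single weight $j$ and norm $1$.

For $k<\kappa$, Proposition \ref{p:shell}(2) gives a primitive $\beta_k$ on $A(s_k/4,4s_k)$. Lemma \ref{l:fixed}, together with \eqref{e:scale} and \eqref{e:core}, gives a primitive $\beta_\kappa$ on $B_{a_0s_\kappa}$. All of these may be taken of weight $j-\frac12$, with $\|\beta_k\|\le Cs_k$.

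For $k<\kappa$ let $f_k\in\sP_{j-1/2}$ be the class of $\beta_k-\beta_{k+1}$ on $A(s_k/4,2s_k)$. If $\sP_{j-1/2}=0$, Lemma \ref{l:patch} finishes the proof. Otherwise write $e=e_{j-1/2}$. By Proposition \ref{p:shell}(1),
\begin{equation}\label{e:fk}
T^{-N/2}\sigma^e|f_k|\le Cs_k\qquad\text{for }s_k/3\le\sigma\le3s_k/2 .
\end{equation}
We look for $g_0,\dots,g_\kappa\in\sP_{j-1/2}$ such that $g_k-g_{k+1}=f_k$ and
\begin{equation}\label{e:gk}
T^{-N/2}|g_k|\max\{(s_k/3)^e,(3s_k)^e\}\le Cs_k .
\end{equation}
By \eqref{e:gap} there are two cases.

If $e\le-\frac12$, put $g_k=\sum_{l=k}^{\kappa-1}f_l$. For $l\geq k$ we have $(s_k/3)^e\le(s_l/3)^e$. So \eqref{e:fk} bounds the left side of \eqref{e:gk} by $C\sum_{l\ge k}s_l\le Cs_k$.

If $e\ge\frac32$, put $g_k=-\sum_{l<k}f_l$. For $l<k$ we have $2s_k/s_l\le1$. So \eqref{e:fk} with $\sigma=3s_l/2$ bounds the left side of \eqref{e:gk} by
\[
C\sum_{l<k}s_l\,(2s_k/s_l)^e\le C\sum_{l<k}s_l\,(2s_k/s_l)^{3/2}\le Cs_k .
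\]

For $k<\kappa$, Proposition \ref{p:shell}(3) now gives a closed form $\Xi_k$ on $V_k$ with class $g_k$ and norm at most $Cs_k$. In the first case $g_\kappa=0$, and we put $\Xi_\kappa=0$. In the second case $g_\kappa$ is a polynomial, and we put $\Xi_\kappa=g_\kappa\circ P$. The maximum principle, \eqref{e:core} and \eqref{e:gk} then give
\[
\|\Xi_\kappa\|_{V_\kappa}\le Cs_\kappa^n(3s_\kappa)^{j-1/2}|g_\kappa|\le CT^{-N/2}(3s_\kappa)^e|g_\kappa|\le Cs_\kappa .
\]
The forms $\omega_k=\beta_k-\Xi_k$ are primitives of $\psi$, and $[\omega_k-\omega_{k+1}]=f_k-g_k+g_{k+1}=0$. Lemma \ref{l:patch} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unif}]
Choose $\sigma\ge1$ with $B_{a_0}\subset\{\rho<\sigma\}$. Choose $a$ with $\{\rho<4\sigma\}\subset B_a$, and $b$ with $B_b\subset\{\rho<1\}$. Let $\mathbb D=\{|u_i|<\sigma^{d_i}\text{ for all }i\}$. Lemma \ref{l:theta} gives assertion (1).

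Let $\psi$ be closed on $B_a$, and let $F$ be the function of Lemma \ref{l:fixed}. The homogeneous parts of $F$ are invariant polynomials $f_j\circ P$, where $f_j$ is the class of the component of $\psi$ of weight $j$. Proposition \ref{p:shell}(1) gives $T^{-N/2}(2\sigma)^j|f_j|\le C\|\psi\|_{B_a}$. Hence $f=T^{-N/2}\sum_{j\geq0}f_j$ converges on $\mathbb D$, and $\sup_{\mathbb D}|f|\le C\|\psi\|_{B_a}$.

On $B_{a_0}$ the form $\psi-(f\circ P)\Theta_T$ is exact, and its norm is at most $C\|\psi\|_{B_a}$. Proposition \ref{p:exact} gives assertion (2). As noted after \eqref{e:scale}, one value of $a$ suffices. This completes the induction.
\end{proof}

\section{The absence of ground states}

We can now prove the main theorem, which we restate.

\begin{thm}
Let $K$ be a compact connected semisimple Lie group. If $\psi$ is a square integrable form on $\fg$ with $H\psi=0$ as a distribution, then $\psi=0$.
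\end{thm}

\begin{proof}
The operator $H$ is elliptic, so $\psi$ is smooth. Let $b$ be given by Theorem \ref{t:unif} with $a=\tau=1$. Let $\chi$ be a smooth radial function with compact support in $B_b$, such that $0\le\chi\le1$ and $\chi=1$ on $B_{b/2}$. Put $\chi_R(Z)=\chi(Z/R)$.

Since $Q^2=0$ and $H\psi=0$, integration by parts gives
\[
\|Q(\chi_R\psi)\|^2+\|Q^*(\chi_R\psi)\|^2=\|[Q+Q^*,\chi_R]\psi\|^2\le CR^{-2}\|\psi\|^2 .
\]
Letting $R\to\infty$ shows that $Q\psi=Q^*\psi=0$.

Let $R\ge1$. By \eqref{e:scale}, $R_R\psi$ is closed for the coupling $T=R^3$. Theorem \ref{t:unif} gives
\begin{equation}\label{e:last}
R_R\psi=(f_R\circ P)\Theta_{R^3}+Q_{R^3}\beta_R\quad\text{on }B_b,\qquad
\sup|f_R|+\|\beta_R\|\le C\|\psi\| ,
\end{equation}
with $C$ independent of $R$.

We first show that $f_R\circ P=0$. By Lemma \ref{l:fixed} there is an entire invariant function $F$ such that $\psi-F$ is exact on $\fg$. The uniqueness in that lemma, applied to \eqref{e:last}, gives
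\[
R^nF(RZ)=R^{3N/2}f_R(P(Z))\qquad\text{for }Z\in B_b .
\]
Thus $|F|\le CR^{-r-N/2}\|\psi\|$ on $B_{bR}$, for every $R\geq1$. Hence $F=0$, and so $f_R\circ P=0$.

Undoing the dilation in \eqref{e:last}, we obtain $\psi=Q\gamma_R$ on $B_{bR}$, with $\|\gamma_R\|\le CR\|\psi\|$. Since $Q^*\psi=0$,
\[
\int\chi_R|\psi|^2=\big\langle[Q^*,\chi_R]\psi,\gamma_R\big\rangle
\le C\,\|\psi\|\,\|\psi\|_{\{|Z|\ge bR/2\}} .
\]
As $R\to\infty$ the left side tends to $\|\psi\|^2$ and the right side tends to $0$. Therefore $\psi=0$.
\end{proof}

\appendix

\section{A homotopy formula on a vector space}\label{a:hom}

This appendix constructs the operators used in Section \ref{s:fast}, whose notation we keep. On $\fm$, with coordinate $x$, put
\[
\eta=([\bar Z_0,x],dx),\qquad\delta_Y=d+\iota_{[Y,x]},\qquad U(Y)=\exp(-\delta_Y\eta)=e^{-q_Y(x)}e^{-d\eta}.
\]
Recall that $\operatorname{Re}q_Y(x)\ge c|x|^2$ for $Y\in B$. The differential forms on $\fm$ in this appendix are not assumed invariant, and $L^2$ denotes the space of those that are square integrable. The square $\delta_Y^2$ is a complex linear combination of Lie derivatives along the action of $\fl$. It annihilates $\eta$, so $\delta_YU=0$.

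\begin{lemma}\label{l:hom}
There are an even functional $\pi(Y):L^2\to\cc$ and an odd operator $M(Y):L^2\to L^2$ such that
\[
\pi\delta_Y=0,\qquad1-U\pi=\delta_YM+M\delta_Y
\]
on smooth forms of compact support. Both are uniformly bounded, holomorphic and $L$-equivariant as functions of $Y\in B$.
\end{lemma}

\begin{proof}
Write $\{\cdot,\cdot\}$ for the anticommutator. We combine three homotopies.

First, let $M_1$ be multiplication by $\eta\int_0^1\exp(-t\delta_Y\eta)\,dt$. It is bounded, because $|x|\int_0^1e^{-ct|x|^2}dt$ is bounded. It satisfies $\{\delta_Y,M_1\}=1-U$.

Next, let $d^*$ be the Euclidean codifferential and put $\square=\{\delta_Y,d^*\}$. Then $\square$ is the Hodge Laplacian plus the constant nilpotent endomorphism $\{\iota_{[Y,x]},d^*\}$, which is linear in $Y$. It commutes with $d^*$. It also commutes with $\delta_Y$, since $[\delta_Y,\square]=[\delta_Y^2,d^*]=0$. Put
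\[
S=e^{-\square},\qquad M_2=d^*\int_0^1e^{-t\square}\,dt .
\]
The Fourier transform shows that $M_2$ is bounded on $L^2$, and that $S$ maps $L^2$ boundedly into the bounded smooth forms with the supremum norm. Moreover $\{\delta_Y,M_2\}=1-S$.

Finally, let $M_3$ be the homotopy of the Poincar\'e lemma. It vanishes on functions, and on forms of degree $k\ge1$ it is
\[
(M_3\omega)(x)=\int_0^1t^{k-1}\,\iota_x\omega(tx)\,dt .
\]
It anticommutes with contraction by a linear vector field. Hence $\{\delta_Y,M_3\}=1-\operatorname{ev}$, where $\operatorname{ev}\omega$ is the value at $0$ of the component of degree zero. We also have $\operatorname{ev}\delta_Y=0$ and $|(M_3\omega)(x)|\le C|x|\sup|\omega|$. Therefore $UM_3S$ is bounded on $L^2$.

Put $\pi=\operatorname{ev}S$ and $M=M_1+UM_2+UM_3S$. Since $U$ and $S$ commute with $\delta_Y$,
\[
\{\delta_Y,M\}=(1-U)+U(1-S)+U(1-\operatorname{ev})S=1-U\pi .
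\]
Holomorphy and equivariance are evident from the formulas.
\end{proof}

\section{Two cohomological lemmas}

The following standard facts were used in Section \ref{s:shell}. We include the short proofs.

\begin{lemma}\label{l:sheaf}
Let $\sF=\sF^+\oplus\sF^-$ be a $\mathbb Z/2$-graded complex of fine sheaves on a metrisable space $X$ of finite covering dimension. Suppose that the odd cohomology sheaf vanishes, and that the even cohomology sheaf $\sO$ satisfies $H^p(X,\sO)=0$ for $p\ge1$. Then the odd cohomology of $\sF(X)$ vanishes, and its even cohomology is $\sO(X)$.
\end{lemma}

\begin{proof}
Let $\sZ^\pm$ be the sheaves of cocycles and let $\sB$ be the sheaf of even coboundaries. There are exact sequences
\begin{gather*}
0\to\sZ^+\to\sF^+\to\sZ^-\to0,\qquad0\to\sZ^-\to\sF^-\to\sB\to0,\\
0\to\sB\to\sZ^+\to\sO\to0 .
\end{gather*}
Let $p\ge1$ and suppose that $H^{p+1}(X,\sZ^\pm)=0$. The first two sequences give $H^p(X,\sZ^-)=H^p(X,\sB)=0$, and the third then gives $H^p(X,\sZ^+)=0$. The supposition holds for large $p$. By descending induction these three groups vanish for $p=1$. So all three sequences remain exact on global sections.
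\end{proof}

The lemma applies to open subsets of $\fg/K$, since this quotient is homeomorphic to a closed subset of a Euclidean space.

\begin{lemma}\label{l:laurent}
Let $\Sigma_S$ be the domains in the proof of Proposition \ref{p:shell}. The \v Cech cohomology of the cover $(\Sigma_{\{i\}})_{1\le i\le r}$ with coefficients in $\sO$ is the direct sum of two spaces. They are the space of series in $\sO(\Sigma_{\{1,\dots,r\}})$ with all exponents nonnegative, placed in degree $0$, and the space of those with all exponents negative, placed in degree $r-1$.
\end{lemma}

\begin{proof}
For $I\subset\{1,\dots,r\}$, let $E_I$ be the space of Laurent series in $\sO(\Sigma_{\{1,\dots,r\}})$ whose exponents are negative exactly for the indices in $I$. Cauchy's formula in each variable gives $\sO(\Sigma_S)=\bigoplus_{I\subset S}E_I$. The \v Cech complex splits accordingly. Its summand for $I$ is the cochain complex, with constant coefficients $E_I$, on the nonempty sets $S\supset I$.

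For $I=\emptyset$ this is the cochain complex of a simplex, with cohomology $E_I$ in degree $0$. For $I=\{1,\dots,r\}$ it has the single term $E_I$ in degree $r-1$. For any other $I$, adding or removing a fixed index outside $I$ is a contracting homotopy. All these maps preserve the degree of homogeneity.
\end{proof}

\end{document}
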